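\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thmx}{Theorem}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\slk}{sl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\Sym}{Sym}

\title[Systoles of dynamically convex three-spheres]{Linking numbers, quasipositive braids, and the systoles of dynamically convex three-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

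\begin{abstract}
Hofer, Wysocki, and Zehnder proved that every dynamically convex Reeb flow on $S^3$ has a periodic orbit which bounds a disc-like global surface of section. We show that every orbit of least period has this property, and that its Conley--Zehnder index is $3$. This was known for uniformly convex hypersurfaces. It follows that the least period of a dynamically convex domain in $\R^4$ equals its Hofer--Zehnder, first ECH, and cylindrical capacities. The proof treats linking numbers as corrections to branches of logarithms, as in the theory of the Rademacher symbol.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In their work on convex energy surfaces \cite{HWZ}, Hofer, Wysocki, and Zehnder reduced a large class of Hamiltonian flows to area-preserving maps of a disc. Let $X\subset\R^4$ be a star-shaped domain, that is, a compact domain whose smooth boundary $Y$ is transverse to the radial vector field. The standard Liouville form restricts to a contact form $\lambda$ on $Y$. A periodic Reeb orbit $\gamma$ has a rotation number $\rho(\gamma)$, which we count in full turns in a global frame of $\ker\lambda$. Its lower semicontinuous Conley--Zehnder index satisfies $\CZ(\gamma)\geq3$ if and only if $\rho(\gamma)>1$. The domain is \emph{dynamically convex} if this holds for every periodic orbit.

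The theorem of \cite{HWZ} says that in this case \emph{some periodic orbit bounds a disc-like global surface of section}. By Hryniewicz \cite{Hr}, the orbits which do so are exactly the \emph{Hopf orbits}, namely the unknotted ones with self-linking number $\slk=-1$.

Let $A_{\min}(X)$ denote the least period, and call an orbit of this period a \emph{systole}. The question whether a systole is a Hopf orbit goes back, in the convex case, to Hofer, Wysocki, and Zehnder. After a result of Hainz--Hamenst\"adt \cite{HH} under curvature pinching, Abbondandolo--Edtmair--Kang \cite{AEK} answered it for uniformly convex domains. Chaidez--Tanny \cite{CT} recently gave a simpler proof for centrally symmetric ones.

The proof in \cite{AEK} rests on Clarke's dual action functional, which requires convexity. Dynamically convex domains form a strictly larger class, even up to symplectomorphism \cite{CE}. To our knowledge, their least period has been compared with their capacities only in the presence of a torus or circle symmetry \cite{GHR,MRV}. We settle the question for the whole class.

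\begin{thmx}\label{main}
Let $X\subset\R^4$ be a dynamically convex domain. Then every systole $\gamma$ is a Hopf orbit with $\CZ(\gamma)=3$. In particular, it bounds a disc-like global surface of section.
\end{thmx}

No nondegeneracy is assumed. Together with a theorem of Edtmair \cite{Ed}, this identifies the least period with the Hofer--Zehnder, first Ekeland--Hofer, first ECH, and cylindrical capacities.

\begin{corx}\label{cap}
Every dynamically convex domain $X\subset\R^4$ satisfies
\[A_{\min}(X)=c_{\rm HZ}(X)=c_1^{\rm EH}(X)=c_1^{\rm ECH}(X)=c_Z(X).\]
If a star-shaped domain $X'$ embeds symplectically into $X$, then $A_{\min}(X')\leq A_{\min}(X)$.
\end{corx}

When $X'$ is a ball, the last assertion extends the Croke--Weinstein inequality \cite{CW} from convex to dynamically convex domains.

Our method has a parallel in the article of Matsusaka--Ueki \cite{MU} on modular knots. Following Ghys \cite{Gh}, they compute the linking number of a closed orbit with a missing knot as \emph{the integer which corrects the branch of a logarithm}. This integer, the Rademacher symbol, also compares two lifts to $\widetilde{{\rm SL}_2}\R$. Linking numbers play a similar role in three steps of our proof.
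\begin{itemize}
\item The rotation numbers of an orbit in different frames differ by linking numbers. This turns dynamical convexity into a condition on braids.
\item The logarithm of $\prod_i(z-z_i)$ measures linking with a braid $\{z_i\}$. An orbit along which it grows most slowly detects whether the braid is strongly quasipositive.
\item The Abel sum of the intersection points of two holomorphic curves in $\R^4$ becomes single-valued after a correction by a linking number.
\end{itemize}
The first two steps show that the orbits of a dynamically convex flow are quasipositive. The third gives the following result, in which nothing is assumed about the other orbits.

\begin{thmx}\label{star}
Let $\gamma$ be a systole of a star-shaped domain in $\R^4$. Suppose that $\CZ(\gamma)\geq3$ and that $\gamma$ is transversely isotopic to a closed quasipositive braid. Then $\slk(\gamma)=-1$ and $\CZ(\gamma)=3$.
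\end{thmx}

Some of our tools have antecedents elsewhere. Maximal unlinked sets of fixed points are familiar from Le Calvez's theory \cite{LC}. The cuts of Section \ref{s3} are a geometric form of the dual Garside structure \cite{BKL,IW}, and the bound on the period in Proposition \ref{negative} parallels the bound of Lee--Lee \cite{LL} on denominators of translation numbers. Abel--Jacobi maps were applied to counts of holomorphic curves by Donaldson and Smith (see \cite{Sm}).

In Section \ref{s2}, we pass to maps of the disc and show that their Nielsen--Thurston pieces inherit the index condition. In Section \ref{s3}, we deduce quasipositivity by a descent on the period. In Section \ref{s4}, we count holomorphic curves asymptotic to a systole and prove the results above. Section \ref{s5} contains an example and some questions.

\section{Rotation numbers on the disc}\label{s2}

In this section, we introduce a class of disc maps which contains our return maps and is closed under taking Nielsen--Thurston pieces. All angles are counted in full turns.

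\subsection{Three frames}

A \emph{disc map} is a homeomorphism $f$ of the closed unit disc $D$ together with an isotopy from the identity. Its trajectories fill the solid torus $D\times\R/\Z$. We regard this as the exterior of an unknotted axis $K\subset S^3$, with the circles $\{z\}\times\R/\Z$ pairwise unlinked.

An interior orbit $\gamma$ of period $n$ is a closed braid $\{z_1(t),\dots,z_n(t)\}$. Its writhe $e(\gamma)$ is the winding number of the discriminant $\prod_{i\neq j}(z_i-z_j)$. For $n=3$, this is the character of the trefoil group which gives the Rademacher symbol in \cite{MU}. With $g$ denoting the Seifert genus, Bennequin's inequality \cite{Be} reads
\begin{equation}\label{ben}
\slk(\gamma)=e(\gamma)-n\leq 2g(\gamma)-1.
\end{equation}

A closed $n$-braid is \emph{strongly quasipositive} if it is the closure of a product of positive band generators \cite{BKL}. Equivalently, it bounds an embedded surface which meets $K$ in $n$ points and meets each page $D\times\{t\}$ in $n$ arcs from the braid to $K$, apart from finitely many positive saddle tangencies. Such a braid is quasipositive and gives equality in \eqref{ben}.

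We consider two kinds of disc maps. The first are smooth in the interior and preserve an area form there. The second are pseudo-Anosov relative to a finite marked set, with $\partial D$ a blown-up puncture; these also preserve an area. In both cases, $f^n$ acts on the circle of directions at a point of $\gamma$, and the isotopy lifts this action to $\R$. Let $\rot(\gamma)$ be its translation number, and put
\[\rho(\gamma)=\rot(\gamma)+n.\]
The rotation number in the Seifert framing of $\gamma$ is
\begin{equation}\label{slope}
\rot(\gamma)+e(\gamma)=\rho(\gamma)+\slk(\gamma).
\end{equation}

\begin{definition}
A disc map of either kind is \emph{convex} if $\rho(\gamma)>1$ for every interior periodic orbit and the rotation number on $\partial D$ is positive.
\end{definition}

\begin{lemma}\label{return}
A dynamically convex flow has a Hopf orbit $K$ whose complement is the interior of the suspension of a convex disc map. The two meanings of $\rho$ agree, and every other periodic orbit is transversely isotopic to the closure of its braid.
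\end{lemma}

\begin{proof}
By \cite{HWZ} and \cite[Proposition 2.8]{FH}, there is a Hopf orbit $K$ and an identification of $Y\setminus K$ with the interior of $D\times\R/\Z$ under which the Reeb field extends smoothly to the boundary and is positively transverse to the pages. We adjust the twisting so that the circles $\{z\}\times\R/\Z$ with $z\in\partial D$ are meridians of $K$. The return map preserves $d\lambda$. The flow on the boundary covers the flow on $K$, so its rotation number is positive.

The frame of $D$ and the global frame of $\ker\lambda$ differ by a class in $H^1(Y\setminus K;\Z)$. Along a meridian of $K$, the radial vector of $D$ is constant in the former and turns once positively in the latter. So this class is $\lk(\cdot,K)$, whose value on $\gamma$ is $n$.

Finally, the open book supports $\ker\lambda$. Giroux's deformation of $\lambda$ to the standard form, through forms with a large $dt$-component, keeps $\gamma$ transverse. Gray's theorem gives the last assertion.
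\end{proof}

\subsection{Unlinked fixed points}

Let $\Lambda$ be a compact connected surface in the plane, and let $F$ be the end of an isotopy of $\Lambda$ starting at the identity. Assume that near each interior fixed point, $F$ is either a diffeomorphism or modelled on a pseudo-Anosov map. A fixed point is \emph{contractible} if its trajectory is null-homotopic. A finite set of fixed points is \emph{unlinked} if the isotopy can be deformed, relative to its ends, so as to fix this set throughout.

\begin{lemma}\label{unlinked}
Suppose that the set $P$ of contractible interior fixed points is compact and contains no point of rotation number $0$. Suppose also that the trajectory of each contractible fixed point on $\partial\Lambda$ is null-homotopic in $\partial\Lambda$. Then $P$ has a maximal unlinked subset, and its cardinality is the fixed point index $\ind(P)$.
\end{lemma}

\begin{proof}
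Suppose that unlinked pairs $z_j\neq z_j'$ converge to one point $z\in P$. This fixed point is not isolated, so $F$ is smooth there. The vector from $z_j$ to $z_j'$ has total winding $0$. In the limit, $DF(z)$ fixes a vector with winding $0$, contrary to the hypothesis. Thus unlinked sets have bounded cardinality. Let $Z$ be a maximal one, and let the isotopy fix $Z$.

Let $P'$ be the set of contractible fixed points on $\partial\Lambda$. The contractible class has index $\chi(\Lambda)=\ind(P)+\ind(P')$. Now blow up $Z$. The contractible class of the new surface contains $P'$. It misses the new circles, since their rotation numbers are not $0$, and it has no interior point, since $Z$ is maximal. Hence $\chi(\Lambda)-\#Z=\ind(P')$.
\end{proof}

\begin{lemma}\label{twist}
Let $\Lambda$ be a disc, and let $F$ preserve a locally finite measure of full support on its interior. Suppose that all interior fixed points have positive rotation number and that the boundary rotation number is not an integer. Then the latter is positive.
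\end{lemma}

\begin{proof}
There is no fixed point on the boundary. By Lemma \ref{unlinked}, some fixed point $z$ is a maximal unlinked set by itself. Blow it up, and suppose that the outer rotation number is negative. We obtain an annulus map with a lift which has no fixed point and moves the two boundary lines in opposite directions. On a cyclic cover of sufficiently large degree, this lift induces a map without fixed points.

By Ker\'ekj\'art\'o's form of the Poincar\'e--Birkhoff theorem (see \cite{Gu}), such a map sends some essential simple closed curve off itself. The region between this curve and the inner boundary has finite measure, which contradicts invariance.
\end{proof}

\subsection{The pieces of a periodic orbit}

Let $f$ be convex, and let $\gamma$ be an interior orbit of period at least $2$. Let $\Sigma$ be $D$ blown up at $\gamma$, and let $\Phi$ be the Nielsen--Thurston form of $f$ on $\Sigma$. Since $\gamma$ is a single orbit, the reducing curves are nested in layers. Thus we have closed braids $\gamma_0,\gamma_1,\dots,\gamma_l=\gamma$, where $\gamma_0$ is the core of the solid torus and $\gamma_i$ is a satellite of $\gamma_{i-1}$.

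Let $G_i$ be the first return map of the corresponding piece, with its inner circles collapsed to marked points. It is a rigid rotation or a pseudo-Anosov map. We make it a disc map by using the Seifert framing of $\gamma_{i-1}$. Its marked points form one orbit $b_i$, which is the pattern of the satellite.

\begin{proposition}\label{pieces}
If $\slk(\gamma_{i-1})\geq-1$, then $G_i$ is convex.
\end{proposition}

\begin{proof}
Write $G=G_i$, and let $d$ be the number of strands of $\gamma_{i-1}$. Let $y$ be an interior point of period $k$ for $G$, or the boundary circle with $k=1$. If $G$ is a rotation, we need only consider its centre. Put $m=kd$. In $\Sigma$, the object $y$ is a point or a boundary circle of the piece. Let $\varrho$ be the rotation number of $\Phi^m$ there, in the frame of $D$. Then $\rot_G(y)=\varrho+ke(\gamma_{i-1})$, so that
\[k+\rot_G(y)=m+\varrho+k\bigl(1+\slk(\gamma_{i-1})\bigr).\]
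Hence $m+\varrho>1$ implies the required inequality at $y$.

We compare $\Phi$ with $f$ on covers of $\Sigma$, compactified by Nielsen's ideal boundary. A lift $\widetilde\Phi$ of $\Phi^m$ determines a lift $F$ of $f^m$ with the same action at infinity. Suppose that $\widetilde\Phi$ is isotopic to the identity, possibly after filling in some punctures. Project two nearby points of the cover to $D$, and follow the vector between them, first along this isotopy and then along the original isotopy of $D$. The two windings differ by an integer. By continuity, this integer is constant and is the same for $F$ as for $\widetilde\Phi$. So at contractible fixed points, and on circles containing them, the rotation numbers upstairs and downstairs differ by a single constant.

\emph{Case 1: $\varrho\in\Z$.} Here $G$ is pseudo-Anosov and the prongs at $y$ are fixed. By the description of fixed point classes in \cite[Section 3]{JG}, the class of $\Phi^m$ at $y$ is carried by a point, a circle, or a connected subsurface, and it has negative index. Let $\Lambda$ be the compactified cover associated with this carrier. It is planar. Choose the lift and its isotopy from the identity so that our class is the contractible one and the rotation number at $y$ is $0$. If $\Lambda$ is a disc, then the lifted prongs are invariant rays to $\partial\Lambda$, so the boundary rotation number is also $0$. Thus the hypothesis of Lemma \ref{unlinked} on $\partial\Lambda$ holds in all cases.

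The corresponding class of $f^m$ has negative index too. If it meets a circle of $\partial\Sigma$, then $f^m$ has rotation number $\varrho$ on that circle. Otherwise it is a compact set in the interior, and Lemma \ref{unlinked} shows that it contains a point of rotation number $0$ in $\Lambda$, hence $\varrho$ in $D$. In either case, the convexity of $f$ gives $m+\varrho>1$.

\emph{Case 2: $\varrho\notin\Z$ and $y$ is an interior point of $G$.} Let $E\subset D$ be the point or disc which is collapsed to $y$. Take the cover associated with $E\setminus\gamma$, using a small disc around $E$ if it is a point. Fill in the punctures inside $E$ and compactify. The result is a disc, and $F$ preserves the lifted area.

Normalize the isotopy so that rotation numbers upstairs exceed those downstairs by $m-1$. Since $f$ is convex, all interior fixed points of $F$ have positive rotation number. A periodic family of disjoint rays of $\widetilde\Phi$ joins $y$ to the boundary, so the boundary rotation number is $\varrho+m-1$. Lemma \ref{twist} shows that it is positive.

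It remains to treat a boundary rotation number of $G$ which is not an integer. For this, we apply Lemma \ref{twist} to $G$ itself.
\end{proof}

\section{The logarithm of a braid}\label{s3}

In this section, we show that a pseudo-Anosov braid is either strongly quasipositive or accompanied by a shorter orbit which twists too little. We refer to \cite{CB} for geodesic laminations. Until Subsection \ref{ss.disc}, let $G$ be a pseudo-Anosov disc map whose marked set is one orbit $b=\{z_1,\dots,z_n\}$.

\subsection{Cuts in the cyclic cover}

Give $\Sigma={\rm int}\,D\setminus b$ a complete hyperbolic metric of area $2\pi(n-1)$. The function
\[\ell(z)=\frac1{2\pi}\,{\rm Im}\log\prod_{i=1}^n(z-z_i)\]
is single-valued on an infinite cyclic cover $\widehat\Sigma$, with a deck transformation $\tau$ satisfying $\ell\circ\tau=\ell+1$. Continuation of the logarithm along the isotopy defines a lift $\widehat G$. The increment of $\ell$ along an unmarked periodic orbit $h$ is $\lk(h,b)$.

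Lift the rectangles of a Markov partition to $\widehat\Sigma$, so that each transition is labelled by a power of $\tau$. Let $r\in\mathbb Q$ be the least mean exponent of a cycle of transitions. Decomposing a path into cycles, we find a constant $c$ such that
\begin{equation}\label{growth}
\ell(\widehat G^kz)-\ell(z)\geq kr-c\qquad(z\in\widehat\Sigma,\ k\geq0).
\end{equation}

\begin{definition}
A \emph{cut} is a closed subsurface $U\subset\widehat\Sigma$ which contains $\{\ell\gg0\}$, misses $\{\ell\ll0\}$, and whose boundary projects bijectively onto $n$ disjoint geodesics joining the points of $b$ to the outer cusp.
\end{definition}

The map $\widehat G$ acts on cuts by straightening, and it preserves inclusions. We have $\tau U\subset U$, and $U\setminus\tau U$ is an ideal $2n$-gon. If $U\subset U'\subset\tau^{-1}U$, then $U'\setminus U$ is a union of ideal polygons with sides alternately in $\partial U$ and $\partial U'$.

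Any two cuts lie in a smallest cut $U\vee U'$. Indeed, $\tau$ maps $U\cup U'$ into its interior, so its frontier embeds in $\Sigma$. As an oriented curve, this frontier has one outgoing end at each point of $b$ and $n$ incoming ends at the outer cusp. It therefore consists of $n$ arcs of the required kind and some circles. The circles miss the arcs, so they enclose no point of $b$. We fill them in and straighten the arcs. By considering areas, we see that every family of cuts contained in a fixed cut also has a join.

\begin{lemma}\label{family}
Let $r'\leq r$ be a rational number with denominator $q$. There are $M\geq1$ and cuts $V_{k,s}$, for $k\in\Z$ and $s\in\frac1q\Z$, such that
\[V_{k,s}\subset V_{k+1,s}\subset V_{k,s-1/q},\qquad \tau V_{k,s}=V_{k,s+1},\qquad \widehat GV_{k+M,s}=V_{k,s+r'}.\]
\end{lemma}

\begin{proof}
Fix a cut $U$, and let $V_s$ be the join of all $\tau^j\widehat G^kU$ with $k\geq0$ and $j+kr'\geq s$. It exists by \eqref{growth}. We have $V_{s+1/q}\subset V_s$, $\tau V_s=V_{s+1}$, and $\widehat GV_s\subset V_{s+r'}$. For $0\leq k\leq M$, put
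\[V_{k,s}=V_s\vee\widehat G^{-1}V_{s+r'+(M-k)/q}.\]
Then $V_{M,s}=\widehat G^{-1}V_{s+r'}$, and $V_{0,s}=V_s$ if $M$ is large. We extend by periodicity.
\end{proof}

To draw this family in the solid torus, give the punctured pages continuously varying hyperbolic metrics, and use $V_{k,s}$ for $k/M\leq t\leq(k+1)/M$. Let $\varphi$ be the angle on $\partial D$. On the outer torus, $d\ell$ is cohomologous to $n\,d\varphi$. After an isotopy in a collar, the outer ends of the arcs of level $s$ therefore lie on the lines
\begin{equation}\label{lines}
n\varphi=s+r't.
\end{equation}

\subsection{The case $r\geq0$}

\begin{proposition}\label{positive}
If $r\geq0$, then $b$ is strongly quasipositive.
\end{proposition}

\begin{proof}
Take $r'=0$. The arcs $\partial V_{k,0}$ sweep out strips, which we join by the polygons $V_{k+1,0}\setminus V_{k,0}$ lying in pages. Since $V_{k+1,0}\subset\tau^{-1}V_{k,0}$, rounding the corners gives an embedded surface. By \eqref{lines}, its boundary consists of $b$ and $n$ meridians of $K$, and we cap off the meridians. Each polygon can be tilted so that its only tangencies with pages are saddles. The cuts grow with $t$, so all these saddles are positive.
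\end{proof}

\subsection{The case $r<0$}

Let $h$ be a periodic orbit of $G$ or the boundary circle. A suspended unstable prong at $h$ meets a torus around $h$ in a closed curve. We call it a \emph{prong curve} of $h$, and denote by $\fr$ its framing by the torus, relative to the Seifert framing.

A periodic leaf of the unstable lamination corresponds to two prongs at some $h$, and it suspends to an annulus or a M\"obius band. An essential two-sided simple closed curve on this band, framed by the band, is isotopic to a framed prong curve of $h$.

\begin{proposition}\label{negative}
If $r<0$, then there is an $h$, which is either the boundary circle or an orbit of period at most $n-1$, with a prong curve $u$ satisfying $\fr(u)\leq2g(u)-1$.
\end{proposition}

The proof occupies the rest of this subsection. We use Lemma \ref{family} with $r'=r$.

\subsubsection{Gaps and chords}
Define pairs of cuts $A_{k,s}\subset B_{k,s}$ by
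\[A_{2k,s}=V_{k,s+1/q},\qquad A_{2k+1,s}=V_{k+1,s+1/q},\qquad B_{2k,s}=B_{2k+1,s}=V_{k,s}.\]
Both increase with the time $k$, and $B_{k+1,s+1/q}\subset A_{k,s}$. So for fixed $k$, the regions
\[R_{k,s}=B_{k+1,s}\setminus A_{k,s}\]
are pairwise disjoint unions of ideal polygons. All choices below are made equivariantly under the two symmetries of Lemma \ref{family}.

A \emph{gap} at time $k$ is a polygon of $B_{k,s}\setminus A_{k,s}$, and its \emph{exits} are its sides in $\partial A_{k,s}$. A gap with $j$ exits has area $2\pi(j-1)$. Summing over the gaps at one time modulo $\tau$, we obtain
\begin{equation}\label{area}
\sum(j-1)\leq n-1.
\end{equation}
A \emph{chord} is a segment of an unstable leaf which crosses a gap from one exit to another. Its \emph{children} are the components of its part outside $A_{k+1,s}$. These are chords at time $k+1$.

\begin{lemma}
After enlarging the $A_{k,s}$ while keeping the properties above, we may assume that chords exist and that every chord has a child.
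\end{lemma}

\begin{proof}
A minimizing cycle gives a leaf $L\subset\widehat\Sigma$ with $\widehat G^mL=\tau^{mr}L$ for some $m>0$. Before straightening, every point of $L$ is the image of a point in a fixed compact piece under a nonnegative power of $\tau^{-mr}\widehat G^m$. By \eqref{growth}, $\ell$ is bounded below on $L$. The largest $s$ with $L\subset V_{k,s}$ is monotone and periodic in $k$, hence constant. For this $s$, we have
\[L\subset B_{k,s},\qquad L\not\subset A_{k,s}\qquad\text{for all }k.\]
No half-leaf stays in a gap, so $L$ contains chords.

If a chord at time $k$ has no child, add to $A_{k,s}$ the ideal quadrilateral spanned by its two exits. The result is a cut contained in both $A_{k+1,s}$ and $B_{k,s}$. All the inclusions persist, and so do the displayed properties of $L$. The sum in \eqref{area} decreases at that time, so the process stops.
\end{proof}

\subsubsection{A leaf of small period}
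Order the gaps at each time and level. Gaps are convex, so a chord has at most one child in each of them. Define its \emph{successor} to be the child in the earliest gap.

Let $Q$ and $Q'$ be gaps at times $k$ and $k+1$ in the same polygon of $R_{k,s}$. Each exit $a$ of $Q$ is equal to, or separated from $Q'$ by, a unique exit $a'$ of $Q'$. A chord from $a_1$ to $a_2$ has a child in $Q'$ if and only if $a_1'\neq a_2'$, and then this child runs from $a_1'$ to $a_2'$.

Thus the ordered pair of exits of an oriented chord, which we call its \emph{type}, determines the type of its successor. There are finitely many types modulo the symmetries. We choose a periodic sequence of successive types, taken with its least period.

This sequence is realized by a periodic leaf. In the universal cover, the half-planes beyond the two exits grow with $k$. Hence the lift of the power of $G$ which follows the sequence once maps each initial half-plane into itself. The leaves joining these half-planes form a nonempty compact ordered set, which is mapped monotonically into itself. One of them is therefore fixed. Let $h$ be the associated orbit or boundary circle.

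\begin{lemma}
If $h$ is an orbit, then its period is at most $n-1$.
\end{lemma}

\begin{proof}
Consider the sequence of gaps visited by our chords. Let $m$ be its least period, counted in iterates of $G$. Its shifts give $m$ distinct itineraries starting at time $0$, modulo $\tau$. For each of them, choose a chord whose successors follow it.

Let $\sigma_1,\dots,\sigma_p$ be the chosen chords in one gap $Q$, with itineraries $w_1<\dots<w_p$ in lexicographic order. Call two exits of $Q$ \emph{$i$-equivalent} if the maps $a\mapsto a'$ along $w_i$ eventually identify them. The ends of $\sigma_i$ are not $i$-equivalent. For $i'>i$, the ends of $\sigma_{i'}$ are $i$-equivalent: where the itineraries first differ, $w_i$ enters an earlier gap, in which the descendant of $\sigma_{i'}$ has no child.

Regard the $\sigma_i$ as edges on the set of $j$ exits of $Q$. In a cycle, the edge of least index $i$ would have $i$-equivalent ends. So there is no cycle, and $p\leq j-1$. Now \eqref{area} gives $m\leq n-1$.

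The itinerary determines a lift of $G^m$ to the universal cover, and a power of this lift fixes a point or cusp over $h$. A lift of an iterate of a pseudo-Anosov map has at most one fixed point or cusp. So the lift of $G^m$ fixes it too.
\end{proof}

\subsubsection{Moving the prong curve to the boundary}
At each time, our periodic leaf gives finitely many oriented chords in $\Sigma$. They have distinct types, hence distinct forward ends. Put a \emph{base point} on each, just before its forward end.

When $k$ increases, slide the base point back along the chord until it is just before the forward end of the successor. Call the traversed segment the \emph{tail}. The tails are disjoint, since the two orientations of a chord have the same successor. The base points trace an essential two-sided simple closed curve $u$ on the suspended leaf, which is a prong curve of $h$.

\begin{lemma}\label{monotone}
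The framed knot $u$ is isotopic to a curve in a collar of the outer torus, framed by the radial direction, along which $t$ increases and $\varphi$ decreases.
\end{lemma}

\begin{proof}
Join each base point to $\partial D$ by a \emph{whisker} running parallel to its exit. Along a common exit, we nest the whiskers so that those starting nearer to $\partial D$ lie farther from the exit. They are then disjoint. By \eqref{lines} and $r<0$, their outer ends move clockwise as long as $k$ is constant.

When $k$ increases, first lengthen each whisker by its tail. Then replace the lengthened whiskers by the new ones, one at a time. We follow the order of the gaps, and along each exit we begin at $\partial D$. The old whiskers are taken much closer to their exits than the new ones.

We claim that a new whisker misses all other whiskers present at that moment. Different levels do not interfere, since the $R_{k,s}$ are disjoint. At one level, a new whisker in a gap $Q'$ could only meet a tail. By the definition of the successor, a chord whose successor lies in a later gap does not meet $Q'$. A tail starting in $Q'$ meets the new whisker only if it leaves through the same exit, nearer to $\partial D$. So every tail in the way has already been removed.

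Since $\ell$ increases counterclockwise, a leaf crossing an exit forwards has $\partial D$ on its right. Thus the new whisker turns right where the lengthened one goes straight on. Together they form an arc across the page. The side of this arc away from the incoming leaf meets $\partial D$ in the clockwise interval from the old end to the new end.

Now push all base points along their whiskers to the collar. At each replacement, the resulting curve runs along the arc just described. Push this arc across the indicated side into the collar, keeping it nearer to the centre than the other strands. This is an isotopy, and it carries the framing by the leaf to the radial framing. All the motion is clockwise, and a small tilt makes $t$ strictly increasing.
\end{proof}

\begin{proof}[Proof of Proposition \ref{negative}]
Let the curve in Lemma \ref{monotone} wind $m$ times in $t$ and $-j$ times in $\varphi$. As a closed $m$-braid about $K$, it has radial framing $\fr(u)=e-j$. Its self-linking number is therefore $\fr(u)+j-m$.

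With the opposite orientation, it is a closed $j$-braid about the core of the solid torus. By symmetry, this braid has self-linking number $\fr(u)+m-j$. Adding the two instances of \eqref{ben} gives $\fr(u)\leq2g(u)-1$.
\end{proof}

\subsection{Theorem on the disc}\label{ss.disc}

\begin{theorem}\label{sqp}
Every interior periodic orbit of a convex disc map is a strongly quasipositive braid.
\end{theorem}

\begin{proof}
We use induction on the period $n$, for all convex maps at once. The case $n=1$ is trivial. For $n\geq2$, we show in turn that the braids $\gamma_0,\dots,\gamma_l$ of Section \ref{s2} are strongly quasipositive. Suppose that $\gamma_{i-1}$ is. Then $\slk(\gamma_{i-1})\geq-1$, so $G_i$ is convex by Proposition \ref{pieces}.

If $G_i$ is a rotation, then $b_i$ is a positive torus braid. Suppose that $G_i$ is pseudo-Anosov with $r<0$, and take $h$ and $u$ from Proposition \ref{negative}. If $h$ is an orbit, then its period is less than $n$, and the induction hypothesis gives $\slk(h)=2g(h)-1$. By \eqref{slope}, $u$ is a cable of $h$ whose slope, in lowest terms, satisfies
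\[\alpha/\beta=\rho(h)+\slk(h)>2g(h).\]
If $h$ is the boundary circle, then the same inequality holds with the unknotted core in place of $h$. We have $\fr(u)=\alpha\beta$, and Schubert's formula gives $2g(u)=2\beta g(h)+(\alpha-1)(\beta-1)$. Hence
\[\fr(u)-2g(u)=\bigl(\alpha-2\beta g(h)\bigr)+(\beta-1)>0,\]
a contradiction. So $r\geq0$, and $b_i$ is strongly quasipositive by Proposition \ref{positive}.

Finally, let $b_i$ have $w$ strands. Take $w$ parallel copies of a surface exhibiting the strong quasipositivity of $\gamma_{i-1}$. They exhibit that of its $w$-fold parallel in the Seifert framing. Inserting $b_i$ adds positive bands and produces $\gamma_i$.
\end{proof}

\section{Holomorphic curves asymptotic to a systole}\label{s4}

In this section, we prove Theorem \ref{star} and deduce the main result. We count curves through several points in two ways: Abel sums show that the number is odd, while the minimality of the period shows that it is even.

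Let $\gamma$ be as in Theorem \ref{star}, with period $T$. Until Subsection \ref{ss.star}, we assume that $\lambda$ is nondegenerate. We identify $\R^4\setminus\{0\}$ with the symplectization $\R\times Y$.

\subsection{Fast curves}

A closed quasipositive braid bounds a symplectic surface in the ball, and a sufficiently slow transverse isotopy traces a symplectic cylinder (\cite{Ru}, \cite[Section 2]{EG}). After rescaling, we obtain an embedded connected symplectic surface $C\subset\R^4$ which agrees with $\R\times\gamma$ outside a compact subset of ${\rm int}\,X$. In this section, $g$ denotes its genus, so that
\[\slk(\gamma)=2g-1.\]
Choose a compatible almost complex structure $J$ which makes $C$ holomorphic and which is cylindrical and adapted to $\lambda$ outside $X$.

By a \emph{curve} we mean a connected finite energy $J$-holomorphic curve in $\R^4$ with exactly one puncture, asymptotic to $\gamma$. Since $\gamma$ is simple, a curve $C'$ is somewhere injective, and we identify it with its image. Its genus $g'$ and its count $\delta\geq0$ of singularities satisfy the adjunction formula $\slk(\gamma)=2g'-1+2\delta$. Thus $g'\leq g$, with equality exactly when $C'$ is embedded.

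We recall the asymptotics from \cite{HWZp}. The winding number of an eigenfunction of the asymptotic operator, in the global frame, is monotone in the eigenvalue. Each winding number occurs with multiplicity two. The condition $\CZ(\gamma)\geq3$ says that all modes of winding at most $1$ decay.

By unique continuation, the end of a curve $C'\neq C$ differs from $\R\times\gamma$. So it approaches $\gamma$ along a decaying eigenfunction, of some winding number $w$. The intersection number of the two curves is the linking number of their ends:
\begin{equation}\label{inter}
C'\cdot C=w+\slk(\gamma).
\end{equation}
The same expression counts the zeros of a solution of the linearized normal equation along an embedded curve.

Following Hryniewicz's terminology for planes, call a curve \emph{fast} if it is $C$ or has $w\leq1$. By \eqref{inter}, the latter means $C'\cdot C\leq2g$. Let $\M$ be the space of fast curves, with the topology of Gromov convergence of their images.

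\begin{lemma}\label{compact}
The fast curves meeting a given compact subset of $\R^4$ form a compact set. For every neighbourhood $N$ of $\gamma$, they all lie in $\R\times N$ outside a sufficiently large ball.
\end{lemma}

\begin{proof}
By \cite{BEHWZ}, a sequence of such curves has a subsequence converging to a holomorphic building with nonempty main level. Each upper level has negative ends of total period at most $T$. Since $T$ is the least period, that level has zero $d\lambda$-energy. Its nonconstant part is then the trivial cylinder over $\gamma$.

By exactness, the main level has only one nonconstant component, which is a curve. This proves the second assertion. Intersections with $C$ are positive and persist under perturbation, so the limit is fast.
\end{proof}

Convergence with multiplicity one is smooth near a smooth point of the limit. Hence no genus escapes along the end, and the embedded curves form an open subset $\M^*\subset\M$.

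Fastness is imposed by an exponential weight at the puncture, for which the Conley--Zehnder index becomes $3$. So fast curves of genus $g'$ have Fredholm index $2g'+2$.

\begin{lemma}\label{generic}
We may choose $J$ and points $p_0,\dots,p_g\in C$ with the following properties.
\begin{enumerate}
\item The fast curves of each genus $g'$ form a manifold of dimension $2g'+2$.
\item The fast curves through all the $p_i$ are embedded and are regular solutions of the point constraints. Those other than $C$ meet $C$ transversely at each $p_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose the cylindrical part of $J$ generically, so that curves contained in the end are regular. An immersed curve of genus $g$ whose weighted asymptotic indices are odd is regular when its Fredholm index exceeds $2g-2$ \cite{We}. Thus $C$ is regular, and $T_C\M$ is a space of normal sections of dimension $2g+2$.

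Two linearly independent sections in $T_C\M$ cannot be real multiples of each other on an open set. Their ratio would be real and holomorphic, hence constant. So we can choose $p_0,\dots,p_g\in C\cap{\rm int}\,X$ successively, each imposing two independent conditions on $T_C\M$.

Now perturb $J$ in ${\rm int}\,X\setminus C$, without changing its jet along $C$. Every other curve either lies in the end or has an injective point in this open set. Standard transversality gives (1) and the regularity in (2). Among curves through all the $p_i$, those of smaller genus, or tangent to $C$ at some $p_i$, have negative index and do not occur.
\end{proof}

\subsection{Abel sums and linking numbers}

Assume $g\geq1$ in this subsection, and let $\overline C=C\cup\{\infty\}$. Replace the point $C\in\M$ by the real projective space of $T_C\M$, and let $Z$ be the one-point compactification of the result. We define
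\[\Theta:Z\longrightarrow\Sym^{2g}(\overline C)\]
as follows. A curve $C'\neq C$ is sent to its intersection divisor with $C$. A line $\R v\subset T_C\M$ is sent to the zero divisor of $v$. The point at infinity of $Z$ is sent to the empty divisor. In each case, we add a multiple of $\infty$ to make the degree $2g$, which is possible by \eqref{inter}.

The map $\Theta$ is continuous. Indeed, curves near $C$ are graphs of sections $v+O(|v|^2)$, and local intersection numbers are positive and stable. So the divisors converge on compact subsets of $C$, and any remaining points tend to $\infty$. By Lemma \ref{compact}, curves tending to the point at infinity of $Z$ leave every compact set.

In the integrable case, Abel's theorem would place the image of $\Theta$ in one linear system. The following is a topological substitute.

\begin{proposition}\label{abel}
The composite of $\Theta$ with the Abel--Jacobi map is null-homotopic.
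\end{proposition}

\begin{proof}
Let $\phi:\overline C\to\R/\Z$ be smooth and zero near $\infty$. The maps $\sum z\mapsto\sum\phi(z)$ represent the pullbacks of all classes in the first integral cohomology of the Jacobian. So it suffices to lift $C'\mapsto\sum_{z\in\Theta(C')}\phi(z)$ to a continuous real function.

Choose a regular value $a\in(0,1)$ such that the closed $1$-manifold $c_a=\phi^{-1}(a)$ misses $\Theta(C')$. Let $\phi_a$ be the branch of $\phi$ with values in $(a-1,a)$. Let $\lk(c_a,C')$ be the intersection number of $C'$ with a compact $2$-chain in $\R^4$ bounded by $c_a$. Put
\[\widetilde\phi(C')=\sum_{z\in\Theta(C')}\phi_a(z)-\lk(c_a,C').\]
If $a$ is increased to $a'$, then $c_{a'}-c_a$ bounds $\phi^{-1}[a,a']\subset C$. Both the sum and the linking number increase by the number of points of $\Theta(C')$ in this region. Hence $\widetilde\phi$ does not depend on $a$.

For fixed $a$, the linking number is locally constant, and it vanishes near the point at infinity. For curves near $C$ in the direction $v$, it depends only on the winding of $v$ along $c_a$, which is the same for $v$ and $-v$. So $\widetilde\phi$ extends continuously to $Z$.
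\end{proof}

\begin{proposition}\label{odd}
The number of fast curves through $p_0,\dots,p_g$ is odd.
\end{proposition}

\begin{proof}
By the Riemann--Roch theorem, $\Sym^{2g}(\overline C)$ is a $\C P^g$-bundle over the Jacobian. By Proposition \ref{abel}, $\Theta$ is homotopic to a map into one fibre. It therefore vanishes on cohomology of degree $2g+2$.

The divisors containing $p_0+\dots+p_g$ form a submanifold $W$ of real codimension $2g+2$. Its preimage consists of the curves other than $C$ through all the $p_i$, since no nonzero $v\in T_C\M$ vanishes at all these points. By Lemmas \ref{compact} and \ref{generic}, this preimage is a finite subset of $\M^*$, and $\Theta$ is transverse to $W$ there.

Let $Z'\subset Z$ consist of the singular curves and the point at infinity. It is closed, and by Lemma \ref{generic} it has covering dimension at most $2g$. Its complement is a manifold of dimension $2g+2$ without boundary. Hence
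\[H_c^{2g+2}(Z\setminus Z';\Z/2)\longrightarrow\check H^{2g+2}(Z;\Z/2)\]
is an isomorphism. The sum of the point classes of $\Theta^{-1}(W)$ is sent to $\Theta^*[W]=0$. So $\Theta^{-1}(W)$ has an even number of points. The curve $C$ contributes one more.
\end{proof}

\subsection{Theorem for star-shaped domains}\label{ss.star}

\begin{proof}[Proof of Theorem \ref{star}]
We first keep the assumption that $\lambda$ is nondegenerate.

\emph{The self-linking number.} Suppose $g\geq1$. Consider the evaluation map from the space of fast curves with $g+1$ marked points to $(\R^4)^{g+1}$. It is proper by Lemma \ref{compact}. The image of the singular curves is closed and is covered by images of manifolds of codimension at least $2$, so its complement is connected. Over this complement, evaluation is a proper smooth map between manifolds of dimension $4g+4$. By Proposition \ref{odd}, its degree modulo $2$ is $1$.

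On the other hand, place one point in ${\rm int}\,X$, and place a second far out in the end, away from $\R\times\gamma$. By Lemma \ref{compact}, no fast curve passes through both. So the image misses an open set, and the degree is $0$. We conclude that $g=0$ and $\slk(\gamma)=-1$.

\emph{The index.} All curves are now embedded planes. Suppose $\CZ(\gamma)\geq4$, so that some mode of winding $2$ decays. Let $E$ be the eigenspace of winding $2$ with the fastest decay. Consider the planes through $p_0$ which decay at least at this rate. They include $C$, and they form a compact space by the proof of Lemma \ref{compact}. Their Fredholm index is $\dim E$.

A linearized solution whose asymptotic coefficient in $E$ vanishes has $w\leq1$. By \eqref{inter}, it has no zero unless it is identically zero. It vanishes at $p_0$, so it is identically zero. Thus the kernel of the linearization injects into $E$. It follows that our space is a regularly cut out closed manifold, and that the asymptotic coefficient is a local diffeomorphism from it to $E$. This is impossible. Hence $\CZ(\gamma)=3$.

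\emph{The degenerate case.} Let $\chi$ be a function equal to $1$ near $\gamma$ and supported in a thin neighbourhood $N$ of $\gamma$. For $(1-\varepsilon\chi)\lambda$, the orbit $\gamma$ has period $(1-\varepsilon)T$, and every orbit of period less than $T$ meets $N$. Perturb further, by a conformal factor, to a nondegenerate form which keeps $\gamma$ as an orbit. If this perturbation is small enough, its systoles meet $N$.

Shrink $N$ and the perturbations. We obtain nondegenerate forms converging to $\lambda$, and a subsequence of their systoles $\gamma_j$ converges smoothly to $\gamma$. The limit is simply covered because the periods are at most $T$. For large $j$, the knot $\gamma_j$ is transversely isotopic to $\gamma$ and has $\rho(\gamma_j)>1$. The nondegenerate case gives $\slk(\gamma)=\slk(\gamma_j)=-1$ and $\CZ(\gamma)\leq\liminf\CZ(\gamma_j)=3$.
\end{proof}

\subsection{Theorem for dynamically convex domains}

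\begin{proof}[Proof of Theorem \ref{main}]
Let $K$ be as in Lemma \ref{return}. If $\gamma=K$, then $\gamma$ is the standard transverse unknot. Otherwise it is transversely isotopic to a closed strongly quasipositive braid, by Theorem \ref{sqp}. In both cases, Theorem \ref{star} applies and gives $\slk(\gamma)=-1$ and $\CZ(\gamma)=3$. Since equality holds in \eqref{ben}, the Seifert genus of $\gamma$ is $0$. So $\gamma$ is a Hopf orbit, and it bounds a disc-like global surface of section by \cite{Hr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cap}]
Edtmair \cite{Ed} proved that the cylindrical capacity of a dynamically convex domain is the least period of a Hopf orbit. By Theorem \ref{main}, we obtain $c_Z(X)=A_{\min}(X)$.

For any star-shaped domain, the other three capacities lie between $A_{\min}$ and $c_Z$. The upper bound holds because they are normalized. For the lower bound, $c_1^{\rm EH}$ is a period, $c_1^{\rm ECH}$ is a nonempty sum of periods, and radial Hamiltonians give $c_{\rm HZ}\geq A_{\min}$. Finally, an embedding of $X'$ into $X$ gives $A_{\min}(X')\leq c_{\rm HZ}(X')\leq c_{\rm HZ}(X)=A_{\min}(X)$.
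\end{proof}

\section{Miscellaneous}\label{s5}

We close with an illustration of the descent and three questions which our argument leaves open.

\subsection{A three-strand example}
The braid $\sigma_1\sigma_2^{-1}$ corresponds to the shortest closed geodesic of the modular orbifold, whose Rademacher symbol is $0$. Its pseudo-Anosov map has $r=-1$, attained at a fixed point $h$ with $\rot(h)=-1/2$. The prong curve is the $(2,-1)$-torus knot, an unknot with framing $-2$, in agreement with Proposition \ref{negative}. Since $\rho(h)=1/2$, this braid cannot occur for a convex disc map.

\subsection{Further problems}

\subsubsection{Pairs of systoles}
Theorem \ref{main} describes each systole separately. Do two distinct systoles always have linking number $1$? Links of systoles of symmetric convex domains are studied in \cite{CT}. Lemma \ref{compact} does not extend to curves with two ends, since these can break.

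\subsubsection{The systolic ratio}
There are dynamically convex forms for which $A_{\min}^2/\int_Y\lambda\wedge d\lambda$ is arbitrarily close to $2$ \cite{ABHS}. By Corollary \ref{cap}, an upper bound for this ratio is equivalent to a bound for the cylindrical capacity in terms of the volume. We do not know whether $2$ is such a bound.

\subsubsection{Higher dimensions}
For convex domains in $\R^{2n}$, the least period equals the symplectic homology capacity \cite{AK,Ir}. It would be interesting to decide whether dynamical convexity suffices when $n\geq3$. Both halves of our proof are specific to dimension four.

\end{document}
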